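\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Out}{{\operatorname{Out}}}
\newcommand{\End}{{\operatorname{End}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\Cl}{{\operatorname{Cl}}}
\newcommand{\fix}{{\operatorname{fix}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\PGL}{{\operatorname{PGL}}}
\newcommand{\PSL}{{\operatorname{L}}}
\newcommand{\PSU}{{\operatorname{U}}}
\newcommand{\AGL}{{\operatorname{AGL}}}
\newcommand{\GaL}{{\Gamma\mathrm{L}}}
\newcommand{\Sp}{{\operatorname{Sp}}}
\newcommand{\GO}{{\operatorname{GO}}}
\newcommand{\csum}{\sideset{}{'}\sum}

\let\ga=\gamma
\let\ka=\kappa
\let\la=\lambda

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

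\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{thmC}{Theorem 3}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The non-coprime $k(GV)$-problem]
 {The non-coprime $k(GV)$-problem\\ for $p$-solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Number of conjugacy classes, $k(GV)$-problem, $p$-solvable groups,
 Cartan matrix}

\subjclass[2020]{20C15, 20C20, 20E45}

\begin{abstract}
Let a finite $p$-solvable group $G$ act faithfully and completely reducibly on
a finite vector space $V$ of characteristic~$p$. We show that for $p\ge5$ the
semidirect product $GV$ has at most $|V|$ conjugacy classes. For $p=2$ and
$p=3$ we obtain the best possible bounds $|V|^{\log_45}$ and $|V|^{\log_911}$.
We deduce a sharp bound for the class number of a solvable group in terms of
its Fitting subgroup, and Wada's conjecture on blocks of $p$-solvable groups
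for $p\ge5$.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Write $k(G)$ for the number of conjugacy classes of a finite group $G$. The
$k(GV)$-theorem, whose proof was completed in 2004 \cite{GMRS}, asserts that
$k(GV)\le|V|$ whenever $V$ is a finite faithful $\FF_pG$-module and $p$ does
not divide $|G|$. By work of Nagao \cite{Na62} this is equivalent to Brauer's
$k(B)$-conjecture for $p$-solvable groups. The inequality can fail when $p$
divides $|G|$, and Guralnick and Tiep \cite[Problem~1.1]{GT05} put forward what
is now called the non-coprime $k(GV)$-problem:
\begin{quote}
 \emph{Let $V$ be a finite faithful completely reducible $\FF_pG$-module. When
 does $k(GV)\le|V|$ hold, and how large can $k(GV)$ be otherwise?}
\end{quote}

They treated almost quasi-simple groups. Linear bounds for several other
classes of modules are due to Guralnick and Mar\'oti \cite{GM13}, the natural
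modules of classical groups were studied by Fulman and Guralnick \cite{FG21},
and large wreath products with semiprimitive top group by Hung, Mar\'oti and
Mart\'inez Madrid \cite{HMM}. The oldest case of the problem is that of
$p$-solvable groups $G$. Here Kov\'acs and Robinson \cite{KR93} showed in 1993
that $k(GV)\le c^{\dim V}|V|$ for an absolute constant $c$ (see also
\cite{LP97}). The $k(GV)$-theorem yields $k(GV)\le|V|\,|G|_p$, and a version of
this bound in mixed characteristic was recently given by Yan
\cite[Prop.~3.1]{Ya26}. Both bounds can exceed $|V|$ by a factor that is
exponential in $\dim V$.

In this paper we determine the optimal exponent for $p$-solvable groups, at
every prime. Set
$$\ga_2:=\log_45=1.160\ldots,\qquad \ga_3:=\log_911=1.091\ldots,\qquad
  \ga_p:=1\ \text{ for }p\ge5.$$

\begin{thmA}
 Let $G$ be a finite $p$-solvable group and $V$ a finite faithful completely
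 reducible $\FF_pG$-module. Then $k(GV)\le|V|^{\ga_p}$. In particular,
 $k(GV)\le|V|$ whenever $p\ge5$.
\end{thmA}

Thus for $p\ge5$ the coprimality assumption in the $k(GV)$-theorem may be
replaced by $p$-solvability and complete reducibility. This has the following
consequence for abstract groups:

\begin{thmB}
 Let $G$ be a finite group.
 \begin{enumerate}
  \item[\rm(a)] If $G$ is $p$-solvable with $O_{p'}(G)=1$, then
   $k(G)\le|O_p(G)|^{\ga_p}$.
  \item[\rm(b)] If $G$ is solvable, then
   $k(G)\le\prod_p|O_p(G)|^{\ga_p}\le|F(G)|^{\log_45}$.
 \end{enumerate}
\end{thmB}

Let $\rho(B)$ denote the largest eigenvalue of the Cartan matrix of a block $B$
with defect group $D$. For $p$-solvable groups one has $\rho(B)\le|D|$, and
Wada \cite{Wa99} conjectured that Brauer's inequality can then be strengthened
to $k(B)\le\rho(B)$.

\begin{thmC}
 Let $p\ge5$ and let $B$ be a $p$-block of a finite $p$-solvable group. Then
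 $k(B)\le\rho(B)$.
\end{thmC}

One of our estimates takes its form from an averaging argument of Malle \cite[Prop.~6.1]{Ma18}.
He bounds the number of characters in a principal block by a sum over the
elements of a defect group, each term being a local character count divided by
an orbit length. The few large terms are offset by the remaining ones, so that
the mean value is at most~1. In
Proposition~\ref{prop:mean} we prove a mean value estimate of this kind for
arbitrary permutation groups, which takes care of induced modules. In
Proposition~\ref{prop:hall} we offset the contribution of the $p$-singular
elements against a surplus in the corresponding sum for a Hall $p'$-subgroup.
The coprime $k(GV)$-theorem is an ingredient of the proof. Through it and other
cited results we depend on the classification of finite simple groups.

\begin{rem}   \label{rem:sharp}
The exponents cannot be improved. We have $k(\AGL_2(2))=5$ and
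$k(\AGL_2(3))=11$, so equality holds in Theorems~1 and~2 for all direct powers
of these groups. The groups $\GL_2(p)\wr C_m$ show that for $p=2,3$ no smaller
exponent works for irreducible modules either. For $p\ge5$ equality holds in
Theorem~1 for Singer cycles.
\end{rem}

\begin{rem}   \label{rem:open}
Two questions are not settled here. We say nothing about groups that are not
$p$-solvable; for these Theorem~1 fails at every $p\ge5$, since
$k(\AGL_2(p))=p^2+p-1$. Also, our bounds do not imply Wada's conjecture for
$p=2,3$.
\end{rem}

Section~\ref{sec:pairs} contains the counting formulas and the known bounds
that we need. Imprimitive modules are the subject of Section~\ref{sec:imprim}.
In Section~\ref{sec:hall} we compare $k(GV)$ with $k(HV)$ for a Hall
$p'$-subgroup $H$. Both methods are applied to primitive linear groups in
Section~\ref{sec:prim}, which ends with the proofs of Theorems~1, 2 and~3.

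\section{Counting commuting pairs} \label{sec:pairs}

All groups and modules are finite. We write $\Cl(G)$ for a set of
representatives of the conjugacy classes of $G$, and $V^*:=\Irr(V)$ for an
abelian group $V$. A sum $\sum'$ runs over commuting pairs. Let $N$ be a
subgroup of some group, normalised by elements $x,y$ with $[x,y]\in N$. We set
$$c_N(x,y):=\frac1{|N|}\,\big|\{(g,h)\in xN\times yN\mid gh=hg\}\big|,\qquad
  k_x(N):=c_N(x,1).$$
The facts in the next lemma are essentially well known; compare \cite{Ga70} and
\cite[\S2]{FG12}. The numbers $k_x(N)$ were used for the $k(GV)$-problem by
Keller \cite{Ke06}.

\begin{lem}   \label{lem:pairs}
 With the above notation the following hold.
 \begin{enumerate}
  \item[\rm(a)] $c_N(x,y)$ is the number of $y$-stable $N$-classes in $xN$, and
   $k_x(N)$ is the number of $x$-stable conjugacy classes of $N$.
  \item[\rm(b)] $c_N(x,y)\le k_z(N)\le k(N)$ for all $z\in\langle x,y\rangle$.
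  \item[\rm(c)] If $M\unlhd N$ is normalised by $x$ and $y$, then
   $$c_N(x,y)=\frac1{|N:M|}\csum c_M(g,h)\le c_{N/M}(x,y)\,\max c_M(g,h),$$
   where $(gM,hM)$ runs over the commuting pairs in $xN/M\times yN/M$.
  \item[\rm(d)] If $N$ is abelian, then $c_N(x,y)\le|C_{N^*}(x,y)|$, with
   equality when $xy=yx$.
 \end{enumerate}
\end{lem}

\begin{proof}
An element $g\in xN$ commutes with exactly $|C_N(g)|$ elements of $yN$ if its
$N$-class is $y$-stable, and with none otherwise. Together with the symmetry of
$c_N$ this gives~(a). The map $(g,h)\mapsto(gh,h)$ shows that
$c_N(x,y)=c_N(xy,y)$. By the Euclidean algorithm we may therefore assume in~(b)
that $zN$ is a power of $xN$, and then $c_N(x,y)\le k_x(N)\le k_z(N)$ by~(a).
Part~(c) follows by sorting the pairs according to their images modulo $M$. If
$N$ is abelian, then $(v,w)\mapsto[xv,yw]$ is an affine map $N\times N\to N$
whose linear part has image $[N,x][N,y]$. So $c_N(x,y)$ is either~0 or
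$|N:[N,x][N,y]|$, which proves~(d).
\end{proof}

Let $M\unlhd\Gamma$ and $M\le L\le\Gamma$. Applying (c) to the conjugates of
$L$ we obtain
\begin{equation}   \label{eq:mean}
 k(L)=\frac1{|\Gamma:M|}\csum_{x,y\in\Gamma/M}\fix_{\Gamma/L}(x,y)\,c_M(x,y),
\end{equation}
where $\fix$ counts common fixed points. For $L=\Gamma$ this gives Gallagher's
inequalities $k(\Gamma)\le\sum_{x\in\Cl(\Gamma/M)}k_x(M)\le k(M)k(\Gamma/M)$,
which we use freely. For a semidirect product with $V$ abelian it gives
\begin{equation}   \label{eq:affine}
 k(GV)=\frac1{|G|}\csum_{x,y\in G}|C_{V^*}(x,y)|=\sum_{\la\in V^*/G}k(G_\la).
\end{equation}

\begin{lem}   \label{lem:split}
 \begin{enumerate}
  \item[\rm(a)] If $V=V_1\oplus V_2$ as a $G$-module and $C=C_G(V_1)$, then
   $k(GV)\le k((G/C)V_1)\,k(CV_2)$.
  \item[\rm(b)] Let $U\unlhd\Gamma$ be abelian, $G=\Gamma/U$, and let $V$ be
   the direct sum of the $G$-composition factors of $U$. Then
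   $k(\Gamma)\le k(GV)$. If $U=O_p(\Gamma)=C_\Gamma(U)$, then $V$ is faithful.
 \end{enumerate}
\end{lem}

\begin{proof}
In (a) the subgroup $CV_2$ is normal with quotient $(G/C)V_1$. In (b) we have
$c_U(x,y)\le|C_{U^*}(x,y)|\le|C_{V^*}(x,y)|$. If $U$ is a faithful module of
$p$-power order, then the kernel on $V$ is a normal $p$-subgroup of $G$.
\end{proof}

We record the results from the literature that are used repeatedly.

\begin{thm}[The $k(GV)$-theorem \cite{GMRS}, with \cite{Na62}]   \label{thm:kGV}
 If $V$ is a faithful $\FF_pG$-module for a $p'$-group $G$, then
 $k(GV)\le|V|$. If $G$ is $p$-solvable with $O_{p'}(G)=1$, then
 $k(G)\le|G|_p$.
\end{thm}

Let $\pi(t)$ be the number of partitions of $t$. Recall that
$\pi(t)\le\pi(t-1)+\pi(t-2)$.

\begin{thm}[Mar\'oti, Garonzi--Mar\'oti]   \label{thm:perm}
 \begin{enumerate}
  \item[\rm(a)] If $T\le\fS_t$ with $t\ge3$, then $k(T)\le3^{(t-1)/2}$.
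  \item[\rm(b)] If $T$ is subnormal in a primitive group of degree $t$, then
   $k(T)\le\pi(t)$.
  \item[\rm(c)] Subgroups of $\fS_6$ have at most $11$ classes, and completely
   reducible subgroups of $\GL_6(2)$ have at most $63$ classes.
 \end{enumerate}
\end{thm}

Part (a) is proved in \cite{Mar05}, and (b) is \cite[Cor.~3.2]{GM15}. For (c)
see Lemma~5.1 and the proof of Theorem~3.1 in \cite{GM15}.

\section{Imprimitive modules} \label{sec:imprim}

\subsection{A mean value estimate}
For a permutation group $T$ on a set $\Omega$ and for $z:=\sqrt3$ let
$$\mu(T,\Omega):=\frac1{|T|}\csum_{x,y\in T}z^{\fix_\Omega(x,y)}
  =\sum_{S\subseteq\Omega}(z-1)^{|S|}\,\frac{k(T_S)}{|T:T_S|},$$
where $T_S$ is the pointwise stabiliser of $S$. The second equality comes from
the binomial theorem. The weights $(z-1)^{|S|}$ add up to $z^{|\Omega|}$, so
the next result says that the weighted mean of the ratios $k(T_S)/|T:T_S|$ is
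at most~1.

\begin{prop}   \label{prop:mean}
 We have $\mu(T,\Omega)\le z^{|\Omega|}$.
\end{prop}

\begin{proof}
We use induction on $t:=|\Omega|$. For $t\le2$ equality holds. First let $T$ be
transitive of degree $t\ge3$, and let $\omega\in\Omega$. Summing the inequality
$z^j\le1+(z-1)jz^{j-1}$ for $j=\fix_\Omega(x,y)$, and using
Theorem~\ref{thm:perm}(a), we find
$$\mu(T,\Omega)\le k(T)+(z-1)\,\mu(T_\omega,\Omega\setminus\{\omega\})
  \le z^{t-1}+(z-1)z^{t-1}=z^t.$$

Now let $\Omega=\Delta\sqcup\Delta'$ with non-empty $T$-stable subsets, and let
$M$ be the kernel on $\Delta$. Fix two commuting cosets $xM,yM$ and a subset
$S\subseteq\Delta'$. If some commuting pair $(g,h)\in xM\times yM$ fixes $S$
pointwise, then there are $|M_S|\,c_{M_S}(g,h)\le|M_S|\,k(M_S)$ such pairs.
Multiplying by $(z-1)^{|S|}$ and summing over $S$ gives
$$\csum_{g\in xM,\,h\in yM}z^{\fix_{\Delta'}(g,h)}\le|M|\,\mu(M,\Delta').$$
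Hence $\mu(T,\Omega)\le\mu(T/M,\Delta)\,\mu(M,\Delta')\le z^t$.
\end{proof}

\subsection{Subgroups of wreath products}
Let $X\le\GL(W)$. For $\ell\ge1$ define
$$\beta_\ell(X):=\max k_x(AW^\ell).$$
Here $x$ runs over the elements of $X\wr\fS_\ell$ that induce an $\ell$-cycle,
and $A$ over the subgroups of $X^\ell$ normalised by $x$ all of whose
coordinate projections are subnormal in $X$. In particular $\beta_1(X)$ is the
maximum of $k(YW)$ over the subnormal subgroups $Y$ of $X$.

\begin{prop}   \label{prop:wreath}
 Let $G\le X\wr\fS_t$ act on $V=W^t$, and assume that all coordinate
 projections of $B:=G\cap X^t$ are subnormal in $X$. Assume that
 $\beta_1(X)\le K$ and $\beta_\ell(X)\le L^\ell$ for all $\ell\ge2$.
 \begin{enumerate}
  \item[\rm(a)] If $x,y\in G/B\le\fS_t$ commute and have $j$ common fixed
   points, then $c_{BV}(x,y)\le K^jL^{t-j}$.
  \item[\rm(b)] If $L=K/\sqrt3$, then $k(GV)\le K^t$.
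 \end{enumerate}
\end{prop}

\begin{proof}
Let $\Delta_1,\Delta_2,\ldots$ be the orbits of $\langle x,y\rangle$. Filter
$BV\le(XW)^t$ by the kernels of the projections to the coordinates in
$\Delta_1\cup\dots\cup\Delta_i$. The factors have the form $A_iW^{\Delta_i}$,
where the coordinate projections of $A_i$ are normal in those of $B$. By
Lemma~\ref{lem:pairs}(c), $c_{BV}(x,y)$ is at most a product of numbers
$c_{A_iW^{\Delta_i}}(x_i,y_i)$ for suitable lifts $x_i,y_i$ of $x,y$.

If $|\Delta_i|=1$, this number is at most $K$. Otherwise $\langle x,y\rangle$
induces a non-trivial regular group on $\Delta_i$, so one of the generators,
say $x$, has all its cycles on $\Delta_i$ of the same length $\ell\ge2$.
Filtering again, now by these cycles, we get
$k_{x_i}(A_iW^{\Delta_i})\le\beta_\ell(X)^{|\Delta_i|/\ell}\le L^{|\Delta_i|}$.
By Lemma~\ref{lem:pairs}(b) this proves~(a). In the situation of (b) it follows
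from \eqref{eq:mean} and Proposition~\ref{prop:mean} that
$k(GV)\le L^t\mu(G/B,\{1,\ldots,t\})\le K^t$.
\end{proof}

The assumption on $B$ is satisfied whenever $G$ permutes the summands of a
direct decomposition of $V$ transitively and $X$ is the group induced on one
summand $W$ by its stabiliser. To estimate the $\beta_\ell(X)$ we introduce
$$\ka(X):=\max\{k(Y)\mid Y\text{ subnormal in }X\},\qquad
  \sigma(X):=\sum_{g\in X}|C_W(g)|=\sum_{w\in W}|X_w|.$$

\begin{lem}   \label{lem:beta}
 For $\ell\ge2$ we have:
 \begin{enumerate}
  \item[\rm(a)] $\beta_\ell(X)\le\sigma(X)$;
  \item[\rm(b)] $\beta_\ell(X)\le\beta_1(X)\,\ka(X)^{\ell-1}$;
  \item[\rm(c)] $\beta_2(X)\le\max\sum_{h\in\Cl(Y/M)}k_h(MW)$, the maximum
   being over all $M\unlhd Y$ with $Y$ subnormal in $X$.
 \end{enumerate}
\end{lem}

\begin{proof}
Let $x$ and $A$ be as in the definition of $\beta_\ell(X)$, and let $g\in xA$.
An element $h\in C_A(g)$ is determined by its first coordinate $h_1$, and the
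same holds for a $g$-fixed vector of $(W^*)^\ell$. So by
Lemma~\ref{lem:pairs}(c),(d)
$$k_x(AW^\ell)\le\frac1{|A|}\sum_{g\in xA}\sum_{h\in C_A(g)}|C_{W^*}(h_1)|
  \le\sigma(X).$$

Next let $M_i$ be the intersection of $A$ with the $i$th factor of $X^\ell$,
and $\hat M:=M_1\times\dots\times M_\ell$. A class of $\hat MW^\ell$ in a coset
$h\hat MW^\ell$, $h\in A$, is a product of $\ell$ classes. If it is stable under
a given $g\in xA$, it is determined by the first of them. Thus
$c_{\hat MW^\ell}(h,g)\le k_{h_1}(M_1W)$. As $h\hat M$ commutes with at most
$|C_{A/\hat M}(h)|$ elements of $xA/\hat M$, Lemma~\ref{lem:pairs}(c) gives
$$k_x(AW^\ell)\le\sum_{h\in\Cl(A/\hat M)}k_{h_1}(M_1W).$$
The group $A/\hat M$ is a quotient of the projection of $A$ to the last
$\ell-1$ coordinates, so it has at most $\ka(X)^{\ell-1}$ classes. This
shows~(b). For $\ell=2$ we have $A/\hat M\cong Y/M_1$, with $Y$ the first
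projection of $A$, whence~(c).
\end{proof}

\subsection{Monomial groups over $\FF_3$}
For $W=\FF_3$ the hypothesis of Proposition~\ref{prop:wreath}(b) with
$K=3^{\ga_3}=\sqrt{11}$ narrowly fails, so this case needs its own argument.

\begin{prop}   \label{prop:monomial}
 Let $G\le\GL_1(3)\wr\fS_t$ and $V=\FF_3^t$. Then $k(GV)\le11^{t/2}$.
\end{prop}

\begin{proof}
Put $K:=\sqrt{11}$ and let $T=G/B$ be the image of $G$ in $\fS_t$. The case
$t=1$ is clear. By induction and Lemma~\ref{lem:split}(a) we may assume that
$T$ is transitive. We have $\beta_1(\GL_1(3))=3$, and
$\beta_\ell(\GL_1(3))\le4$ for $\ell\ge2$ by Lemma~\ref{lem:beta}(a). So
$c_{BV}(x,y)\le3^j2^{t-j}$ in the notation of
Proposition~\ref{prop:wreath}(a). For $t=2$ this gives
$k(GV)\le(9+3\cdot4)/2<11$.

Let $T$ be primitive with $t\ge3$, and let $G_1$ be the stabiliser of the first
summand. Since $(3/2)^j(1-j/3)\le1$ for all integers $j\ge0$, we have
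$c_{BV}(x,y)\le2^t+\frac j3c_{BV}(x,y)$. By \eqref{eq:mean},
Theorem~\ref{thm:perm}(b), Lemma~\ref{lem:split}(a) and induction,
$$k(GV)\le2^tk(T)+\tfrac13k(G_1V)\le2^t\pi(t)+K^{t-1}.$$
Now $2^t\pi(t)\le(K-1)K^{t-1}$ holds for $t=3,4$, and then for all $t\ge3$
because $2K+4\le K^2$.

Finally let $T$ be imprimitive, with minimal blocks of size $s\ge2$. Let $P$ be
the primitive group induced on a block, and $X\le\GL_1(3)\wr P$ the group
induced on the corresponding subspace $W=\FF_3^s$. By induction
$\beta_1(X)\le K^s$. Let $x,A$ be as in the definition of $\beta_\ell(X)$,
$\ell\ge2$, and let $\bar A$ be the image of $A$ in $P^\ell$. Every element of
$xA$ has at most $s$ cycles on the $\ell s$ coordinates, none of length~1. So
$k_x(AW^\ell)\le4^sk_x(\bar A)\le2^{s\ell}k_x(\bar A)$ by
Lemma~\ref{lem:pairs}(c). In view of Proposition~\ref{prop:wreath}(b) it
suffices to show that $k_x(\bar A)\le b_s^\ell$, where $b_s:=(K/2)^s/\sqrt3$.

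For $s\ge5$ we use $k(\bar A)\le\pi(s)^\ell$; the inequality $\pi(s)\le b_s$
holds for $s=5,6$ and thus for all $s\ge5$. For $s\le4$ the proof of
Lemma~\ref{lem:beta}(a), with $W$ omitted, gives $k_x(\bar A)\le|P|$. As
$b_2^2>2$, $b_3^2>6$ and $b_4^2>19$, this only leaves $s=4$, $\ell=2$. There
the proof of Lemma~\ref{lem:beta}(c) gives $k_x(\bar A)\le k(M)k(Y/M)$ for some
$M\unlhd Y$ subnormal in $\fS_4$, and this is at most~12.
\end{proof}

\section{Comparison with a Hall subgroup} \label{sec:hall}

In this section $G$ is a $p$-solvable group of order divisible by $p$, and $V$
is a faithful completely reducible $\FF_pG$-module. We set
$$N:=O_{p'}(G),\quad \bar G:=G/N,\quad a:=|G|_p,\quad
  \tau:=\max\{|C_V(u)|\mid u\in G\text{ of order }p\}.$$
Since $O_p(G)=1$ we have $C_G(N)\le N$, and $k(\bar G)\le a$ by
Theorem~\ref{thm:kGV}.

\begin{lem}   \label{lem:twisted}
 For every $p$-element $u\in G$ we have $k_u(NV)\le|C_V(u)|$.
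\end{lem}

\begin{proof}
By Sylow's theorem the $p$-part of any $g\in uN$ is an $N$-conjugate $u'$ of
$u$. So the commuting pairs in $uN\times N$ are, without repetition, the pairs
$(u'm,h)$ with $u'\in u^N$ and with $m,h\in C_N(u')$ commuting. Put
$C:=C_N(u)$ and $U:=C_{V^*}(u)$. Then Lemma~\ref{lem:pairs} and
\eqref{eq:affine} give
$$k_u(NV)=\frac1{|C|}\csum_{m,h\in C}|C_U(m,h)|=k(CU^*).$$
By Thompson's $P\times Q$-lemma $C$ acts faithfully on $U$. So
$k(CU^*)\le|U|=|C_V(u)|$ by Theorem~\ref{thm:kGV}.
\end{proof}

\begin{prop}   \label{prop:hall}
 \begin{enumerate}
  \item[\rm(a)] We have $k(GV)\le|V|+a\tau$. If $\bar G$ is a $p$-group, then
   $k(GV)\le|V|/a+a\tau$.
  \item[\rm(b)] If $a^4\tau\le|V|$, or if $a=p$ and $p(p+1)\tau\le|V|$, then
   $k(GV)\le|V|$.
 \end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be a Hall $p'$-subgroup of $G$. Call a commuting pair $(x,y)$ in
$\bar G$ singular if $p$ divides $|\langle x,y\rangle|$, and let $\nu$ be the
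number of singular pairs. Then $\nu\le k(\bar G)|\bar G|\le a|\bar G|$. For a
singular pair, $c_{NV}(x,y)\le\tau$ by Lemmas~\ref{lem:pairs}(b)
and~\ref{lem:twisted}. Any other pair lies in a conjugate of $H/N$, so it fixes
at least one point of $G/H$, and the pair $(1,1)$ fixes $a$ points. Comparing
\eqref{eq:mean} for $GV$ and for $HV$ we obtain
\begin{equation}   \label{eq:hall}
 k(GV)\le k(HV)+\frac{\nu\tau-(a-1)k(NV)}{|\bar G|}.
\end{equation}
As $k(HV)\le|V|$, this proves (a).

For (b) we may assume that $k(NV)>|V|/a$, since otherwise
$k(GV)\le k(NV)k(\bar G)\le|V|$. By \eqref{eq:hall} it is then enough to see
that $\nu\tau\le(a-1)|V|/a$. If $a=p$, then $\bar G\le\AGL_1(p)$, so
$\nu=p^2-1$ and the condition $p(p+1)\tau\le|V|$ suffices. In general $H/N$
acts faithfully on the Frattini quotient of $O_p(\bar G)$, which has order at
most $a$. Halasi and Podoski \cite{HP16} have shown that in any faithful
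coprime module there are two vectors whose stabilisers intersect trivially.
Hence $|H:N|\le a(a-1)$ and $\nu\le a^3(a-1)$, so $a^4\tau\le|V|$ suffices.
\end{proof}

The next statement is of Hall--Higman type.

\begin{lem}   \label{lem:tau}
 Assume that $V$ is homogeneous as an $N$-module. Then $\tau\le|V|^{2/(p+1)}$
 and $\tau\le|V|/p^{p-2}$.
\end{lem}

\begin{proof}
Let $u\in G$ have order $p$, and let $U$ be a composition factor of the
$N\langle u\rangle$-module $\overline\FF_p\otimes V$. It suffices to show that
$u$ has at most $2\dim U/(p+1)$ Jordan blocks on $U$, one of them of size at
least $p-1$. The irreducible $N$-constituents of $\overline\FF_p\otimes V$ are
Galois conjugate, so they are faithful. As $u$ does not centralise $N$, it acts
non-trivially on $U$.

If $U_N$ is reducible, then $U$ is induced from $N$, hence free over
$\langle u\rangle$, and we are done. Otherwise $U_N$ affords a $u$-invariant
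$\theta\in\Irr(N)$. Let $m$ be the degree of its Glauberman correspondent in
$\Irr(C_N(u))$. The algebra $\End(U)$ is a block of $\overline\FF_pN$, so it is
a permutation module for $\langle u\rangle$, and its Brauer quotient is the
block of the Glauberman correspondent (see \cite{Al76}), of dimension $m^2$. By
the classification of endo-permutation modules for a group of order $p$
\cite{Da78}, $U$ is the direct sum of a free $\langle u\rangle$-module and of
$m$ Jordan blocks of the same size $1$ or $p-1$.

If this size is $p-1>1$, the claim is clear. Otherwise $\theta(1)=m+pw$ with
$w\ge1$, and there are $m+w$ blocks. By a theorem of Geck \cite{Ge20}, building
on Hartley and Turull \cite{HT94}, the degree of the Glauberman correspondent
divides $\theta(1)$. As $m$ is prime to $p$ we get $m\le w$, which is
equivalent to $m+w\le2\theta(1)/(p+1)$.
\end{proof}

\section{Primitive modules} \label{sec:prim}

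Let $X\le\GL(W)$ be $p$-solvable, irreducible and primitive, where
$W=\FF_p^n$, and set $K:=|W|^{\ga_p}$. Up to the end of
Section~\ref{subsec:ineq} \emph{we assume that Theorem~1 holds, in every
characteristic, for all modules of order less than $|W|$.}

\subsection{Structure} \label{subsec:struct}
We recall the standard description of primitive linear groups. Let
$F\cong\FF_q$, $q=p^f$, be maximal among the subfields of $\End(W)$ normalised
by $X$. Put $d:=\dim_FW=n/f$, $X_0:=C_X(F)$ and $Z:=X\cap F^\times$, so that
$X/X_0$ is cyclic of order dividing $f$. If $M\unlhd X$ lies in $X_0$, its
$F$-span $F[M]$ is semisimple. The centre of $F[M]$ is a field by primitivity,
so it equals $F$, and $F[M]$ is a full matrix algebra over $F$. In particular
$Z(M)\le Z$. If $X_0=Z$, then $F$ and $X$ generate a cyclic algebra over a
finite field with maximal subfield $F$, which forces $d=1$.

For $d>1$ choose successively minimal normal subgroups $N_i/Z$ of $X/Z$ with
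$N_i\le C_{X_0}(N_1\cdots N_{i-1})$, until $C_{X_0}(N_1\cdots N_s)=Z$. The
algebras $F[N_i]$ commute, so their degrees $d_i\ge2$ satisfy
$d_1\cdots d_s\mid d$. Moreover $X_0/Z$ embeds into $A_1\times\dots\times A_s$,
where $A_i:=X_0/C_{X_0}(N_i)\le\PGL_{d_i}(q)$. Consequently
\begin{equation}   \label{eq:prod}
 \ka(X)\le f(q-1)\prod_i\ka(A_i),\qquad |X|_p\le f_p\prod_i|A_i|_p.
\end{equation}
Each factor is of one of the following two types.
\begin{enumerate}
 \item[(E)] $N_i/Z$ is elementary abelian of order $d_i^2$, where $d_i=r^b$
  for a prime $r$ dividing $q-1$. Then $A_i$ is an extension of $N_i/Z$ by a
  completely reducible subgroup $Y_i$ of $\Sp_{2b}(r)$.
 \item[(S)] $N_i/Z\cong S^m$ for a non-abelian simple $p'$-group $S$. Then
  $S^m\le A_i\le\Aut(S)\wr\fS_m$ and $d_i=e^m$, where $e\ge2$ is the degree of
  an absolutely irreducible projective representation of $S$ over $F$, hence
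  also of a complex one.
\end{enumerate}
Type (S) does not occur for $p=2$. For $p=3$ it forces $S$ to be a Suzuki
group, so that $e\ge14$. If $d_i=2$, then $q$ is odd and $A_i$ is $\fA_5$ or a
subgroup of $\fS_4$.

\begin{lem}   \label{lem:p-part}
 The number $|A_i|_p$ is at most $d_i^{3/2}$ if $p\ge5$, at most
 $d_i^{2.38}/\sqrt3$ if $p=3$, and at most $d_i^{2.53}/2$ if $p=2$.
\end{lem}

\begin{proof}
In type (E) we have $|A_i|_p\le|\Sp_{2b}(r)|_p$. For $p=2$ this equals
$(r^2-1)_2^b\,(b!)_2\le(4r+4)^b/2$, and $4r+4\le r^{2.53}$. For odd $p$ let $o$
be the order of $r^2$ modulo $p$ and $w:=\lfloor b/o\rfloor$; we may assume
$w\ge1$. Then
$$|\Sp_{2b}(r)|_p=(r^{2o}-1)_p^w\,(w!)_p\le(r^o+1)^wp^{(w-1)/(p-1)}.$$
For $p=3$ we have $o=1$ and $\sqrt3(r+1)\le r^{2.38}$. For $p\ge5$ we have
$r^o\ge4$ and $p^{1/(p-1)}(r^o+1)\le\frac32(r^o+1)\le r^{3o/2}$.

In type (S) we have $|A_i|_p\le(\sqrt3\,|\Out(S)|_p)^m$. If $p$ divides
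$|\Out(S)|$, then $S$ is of Lie type over a field of degree $h$ over its prime
field, with $|\Out(S)|_p=h_p$. By \cite{LS74} then $e\ge(2^h-1)/2\ge h\ge3$.
So $|A_i|_p\le d_i^{3/2}$ in any case, which is also enough for $p=3$.
\end{proof}

\subsection{Class numbers of subnormal subgroups}
Set $\eta(d):=q^d/(3f(q-1))$. Observe that $\eta(d)\ge q^{d-2}$ for $q\ne4$,
that $\eta(d)\ge3^d/6$ for $q\ge3$, $d\ge4$, and that $\eta(d)\ge5^d/12$ for
$q\ge5$, $d\ge4$.

\begin{lem}   \label{lem:factor}
 We have $\ka(A_i)\le\eta(d_i)$ unless $d_i=2$, $(d_i,q)=(3,4)$ or
 $(d_i,q)=(4,3)$. In these cases $\ka(A_i)$ is at most $5$, $11$, $25$,
 respectively.
\end{lem}

\begin{proof}
The case $d_i=2$ is clear, so let $d_i\ge3$. First let $A_i$ be solvable, hence
of type (E) with Fitting subgroup $N_i/Z$. A subnormal subgroup $A$ of $A_i$
has Fitting subgroup $U:=A\cap N_i/Z$. As $d_i^2<|W|$,
Lemma~\ref{lem:split}(b) and our inductive assumption give
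\begin{equation}   \label{eq:solv}
 k(A)\le|U|^{\ga_r}\le d_i^{2\ga_r}.
\end{equation}
For $d_i=3$ this is $11$, while $\eta(3)\ge19$ if $4<q\equiv1\pmod3$. For
$d_i=4$ it is $25<5^4/12$, and for $d_i\ge5$ it is at most $3^{d_i}/6$.

Next let $A_i$ be non-solvable of type (E), so $p$ is odd and $d_i\ge4$. Any
subgroup $Y$ of a group $\Gamma$ satisfies $k(Y)^2\le|\Gamma|\,k(\Gamma)$ (see
\cite[Lemma~2.1]{GM15}). As $|\Sp_{2b}(r)|\le d_i^{2b+1}$, and
$k(\Sp_{2b}(r))\le27.2\,d_i$ by \cite[Thm.~1.1]{FG12}, we get
$\ka(A_i)\le5.3\,d_i^{b+3}$. If $r$ is odd, then $q\ge2r+1$; the bound is below
$q^{d_i-2}$ for $d_i\ge7$, and below $11^5/30\le\eta(5)$ for $d_i=5$. Let
$r=2$. If $p=3$, then $|\Sp_{2b}(2)|$ is divisible by the order of a Suzuki
group, so $b\ge6$ and the bound is below $3^{d_i}/6$. If $p\ge5$ and $b\ge4$,
it is below $5^{d_i}/12$. For $b=3$, Theorem~\ref{thm:perm}(c) gives
$\ka(A_i)\le64\cdot63<5^8/12$. For $b=2$ the order of
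$Y_i\le\Sp_4(2)\cong\fS_6$ is divisible by~5, so $p\ge7$. A non-trivial element
of $Y_i$ fixes at most 8 elements of $N_i/Z$, so
$\ka(A_i)\le16+10\cdot8<7^4/18\le\eta(4)$, again by Theorem~\ref{thm:perm}(c).

In type (S) let $c$ be the largest class number of an almost simple group with
socle $S$. Then $\ka(A_i)\le2^{m-1}c^m$. By the classification of complex
linear groups of small degree (see \cite[\S8.5]{Fe71}), and by \cite{Atl}, the
possibilities for $e\le6$ are as follows, each line including the groups of the
previous ones:
$$\begin{array}{c|l|c}
 e& S& c\le\\
\noalign{\hrule}
 2& \fA_5& 7\\
 3& \fA_6,\ \PSL_2(7)& 13\\
 4,5& \fA_7,\ \PSL_2(11),\ \PSU_4(2)& 25\\
 6& \PSL_2(13),\ \PSL_3(4),\ \PSU_3(3),\ \PSU_4(3),\ J_2& 160
\end{array}$$
For $e\ge7$ we claim that $c\le\max\{100e^2,2^e\}$. Indeed, if $S$ is of Lie
type and of rank $l$ over a field with $q_0$ elements, then $c\le100q_0^l$ by
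\cite[Cor.~1.2]{FG12}, and $q_0^l\le e^2$ by the degree bounds in \cite{LS74}.
If $S$ is alternating, its degree is at most $e+1$, so $c\le2^e$. If $S$ is
sporadic or the Tits group, then $c\le2\cdot194$.

It follows that $c\le\eta(e)$ for all $e\ge3$. For $e=3$ note here that
$q\ne5$, as $7\nmid|\GL_3(5)|$, so that $\eta(3)\ge19$; for $p=3$ recall that
$e\ge14$. This settles $m=1$. If $e=m=2$, then $p\ge7$ and
$\ka(A_i)\le98<\eta(4)$. In all other cases with $m\ge2$ we have
$\ka(A_i)\le(2c)^m\le q^{em}\le q^{e^m-2}\le\eta(d_i)$.
\end{proof}

\begin{prop}   \label{prop:kappa}
 If $d\ge3$ and $(d,q)\ne(3,4)$, then $\ka(X)\le K/3$. If $(d,q)=(4,3)$, then
 $\ka(X)\le34$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:factor} we always have $\ka(A_i)\le q^{d_i}$, and
$\sum_i d_i\le d$. So if $\ka(A_i)\le\eta(d_i)$ for some $i$, then
$\ka(X)\le q^d/3$ by \eqref{eq:prod}. Assume that all factors are exceptions in
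Lemma~\ref{lem:factor}. If $q\ge5$, then $d\ge\max\{4,2^s\}$ and
$3\ka(X)\le q^25^s\le q^d$. If $q=4$, then $d\ge\max\{6,3^s\}$ and
$3\ka(X)\le18\cdot11^s\le4^d$. If $q=3$ and $d_1\cdots d_s=2^j$, then
$3\ka(X)\le6\cdot5^j\le3^d$, unless $d=4$ and $j=2$.

In this last case $R:=N_1\cdots N_s$ is extraspecial of order~32, and $X/R$ is
a solvable, completely reducible subgroup of $\GO_4^+(2)\cong\fS_3\wr C_2$ or
of $\GO_4^-(2)\cong\fS_5$. Subgroups of these two groups have at most 9
classes. Let $Y$ be subnormal in $X$. The argument for \eqref{eq:solv} applies
to $YZ/Z$. If $R\le Y$, then at most $k(Y/R)$ characters of $Y$ lie above the
unique faithful irreducible character of $R$, so $k(Y)\le k(Y/Z)+9\le34$.
Otherwise $|(YZ\cap R)/Z|\le8$ and $k(Y)\le2\cdot8^{\ga_2}<34$. Since $K=121$,
we are done.
\end{proof}

We can now verify the hypothesis of Proposition~\ref{prop:wreath}(b).

\begin{prop}   \label{prop:tame}
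 If $|W|\ge4$ and $\beta_1(X)\le K$, then
 $\beta_\ell(X)\le(K/\sqrt3)^\ell$ for all $\ell\ge2$.
\end{prop}

\begin{proof}
If $\ka(X)\le K/3$, this follows from Lemma~\ref{lem:beta}(b). So by
Proposition~\ref{prop:kappa} we may assume that $d\le2$ or $(d,q)=(3,4)$. By
Lemma~\ref{lem:beta}(a) we are done whenever $\sigma(X)\le K^2/3$.

Let $(d,q)=(3,4)$, so $K=125$. Then $R:=N_1$ is extraspecial of order~27 and
exponent~3. The group $X/R$ is an irreducible subgroup of
$\GL(R/Z)=\GL_2(3)$, as elements outside $X_0$ act with determinant $-1$. On
$W\setminus\{0\}$ the group $R$ has one regular orbit and four orbits of
length~9, corresponding to the four lines in $R/Z$. Thus
$\sigma(X)\le1296+27\cdot48+36\cdot36<K^2/3$.

Let $d=2$, so $|X|\le60f(q-1)$. The stabiliser in $X_0$ of a non-zero vector
embeds into $\fS_4$ or $\fA_5$, and it is an extension of a $p$-group by a
cyclic group of order dividing $q-1$. Hence it has order at most~6, and
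$\sigma(X)\le60f(q-1)+6f(q^2-1)\le q^4/3$ for $q\ge7$. For $q=5$ we get
$\sigma(X)\le96+24\cdot4<5^4/3$.

For $d=1$ we have $\sigma(X)\le\sigma(\GaL_1(q))=2f(q-1)$, and this is at most
$K^2/3$ unless $q\in\{4,8\}$.

There remain the following three cases:
$$\begin{array}{c|l|cc}
 (d,q)& X& \sigma(X)\le& K^2\\
\noalign{\hrule}
 (1,4)& C_3,\ \fS_3& 12& 25\\
 (1,8)& C_7,\ C_7\rtimes C_3& 42& 125\\
 (2,3)& \SL_2(3),\ \GL_2(3)& 96& 121
\end{array}$$
In each of them $\sigma(X)\le(K/\sqrt3)^3$, so only $\ell=2$ is in question,
and we use Lemma~\ref{lem:beta}(c). For $M=1$ the sum there is
$\sum_{h\in\Cl(Y)}|C_W(h)|$, which is at most $7$, $20$, $30$, respectively.
For $M\ne1$ it is at most $k(Y/M)\,k(MW)$. In the first two cases this is at
most $2\cdot4$ and $3\cdot8$. In the third it is at most $5\cdot6$ if $|M|=2$,
and at most $3\cdot11$ otherwise. All these values are below $K^2/3$.
\end{proof}

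\subsection{The inequality for primitive groups} \label{subsec:ineq}

\begin{thm}   \label{thm:prim}
 We have $k(XW)\le K$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:kGV} we may assume that $a:=|X|_p>1$. Normal subgroups of
$X$ act homogeneously on $W$, so all of Section~\ref{sec:hall} applies.

\smallskip\noindent\emph{The case $p\ge5$.}
We check the conditions of Proposition~\ref{prop:hall}(b). If $a=p$, then
$p(p+1)\tau\le p^3\tau\le|W|$ by Lemma~\ref{lem:tau}. Let $a=p^j$ with $j\ge2$.
As $\tau\le|W|^{1/3}$, it suffices to show that $n\ge6j$. By \eqref{eq:prod}
and Lemma~\ref{lem:p-part} we have $5^j\le n^{3/2}$, which is enough for
$j\ge3$.

So we need to see that $n\le11$ implies $a\le p$. If $p\mid f$, then $f_p=p$
and $d\le2$, so $a=p$. Let $p\nmid f$. A factor of type (S) with $d_i\le11$ is
a $p'$-group, since $m\le3$ and since $p\mid|\Out(S)|$ would force $e>15$. A
factor of type (E) of order divisible by $p$ has $d_i\ge4$, so there is at most
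one. For it $Y_i$ lies in $\Sp_4(2)$, $\Sp_6(2)$, $\Sp_4(3)$ or $\SL_2(r)$ with
$r\le11$, and none of these has order divisible by $p^2$.

\smallskip\noindent\emph{The case $p=3$.}
Here $\tau\le3^{\lfloor n/2\rfloor}$, and by Proposition~\ref{prop:hall}(a) we
are done if $a\tau\le11^{n/2}-3^n$. Lemma~\ref{lem:p-part} gives
$a\le n^{2.38}/\sqrt3$. The resulting inequality holds for $n=8$, and hence for
all $n\ge8$. If $n\le7$, then all $d_i$ lie in $\{2,4\}$. So $a=3$, or $a=9$ and
$(d,q)\in\{(2,27),(4,3)\}$. The inequality then holds unless $n=2$, or
$(d,q)=(4,3)$ and $a=9$. For $n=2$ the group $X$ is $\SL_2(3)$ or $\GL_2(3)$,
with $k(XW)=10$ or $11$.

In the remaining case the group $R$ from the proof of
Proposition~\ref{prop:kappa} is of plus type, and $X$ contains
$\SL_2(3)\circ\SL_2(3)$, acting on $W^*$ as on $2\times2$-matrices. This
subgroup has three orbits on non-zero matrices, distinguished by the
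determinant. The stabilisers in $R$ are trivial for matrices of rank~1 and have
order~4 for invertible ones. As subgroups of $X/R$ have at most 9 classes,
\eqref{eq:affine} gives $k(XW)\le34+9+2\cdot36<121$.

\smallskip\noindent\emph{The case $p=2$.}
Now $K=5^{n/2}$. If $d=1$, then $X$ has a normal 2-complement, $a$ divides $n$
and $\tau=2^{n/2}$. So $k(XW)\le2^n/a+a2^{n/2}\le K$ for $n\ge4$ by
Proposition~\ref{prop:hall}(a), while $XW\cong\fS_4$ for $n=2$.

Let $d>1$. Then $f\ge2$ and $\tau\le2^{2n/3}$, and we are done if
$a\tau\le5^{n/2}-2^n$. Lemma~\ref{lem:p-part} gives $a\le(n/2)^{2.53}$. The
resulting inequality holds for $n=18$, and hence for all $n\ge18$. Since some
odd prime divides both $d$ and $q-1$, the only smaller values are $n=12$ and
$n=6$. For $n=12$ we have $s=1$, $d_1=3$ and $a\le32$, and
$32\cdot2^8<5^6-2^{12}$. For $n=6$ we have $(d,q)=(3,4)$, and we use the orbits
described in the proof of Proposition~\ref{prop:tame}, for $W^*$ in place of
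$W$. Being irreducible, $X/R$ has at most two orbits on the lines of $R/Z$.
Subgroups of $\GL_2(3)$ have at most 8 classes, and at most 6 if they fix a
line. Moreover $k(X)\le3k(X/Z)\le33$, as in \eqref{eq:solv}. So
$k(XW)\le33+8+2\cdot3\cdot6<125$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~1]
We argue by induction on $|V|$, for all primes at once. By
Lemma~\ref{lem:split}(a) and Clifford's theorem we may assume that $V$ is
irreducible, and by Theorem~\ref{thm:prim} that it is imprimitive. Write
$V=W^t$ with $G$ permuting the summands transitively and with $t\ge2$ maximal.
The group $X$ induced on $W$ is then $p$-solvable, irreducible and primitive.
If $|W|=2$, then $G$ permutes a basis of $V$, contrary to irreducibility. If
$|W|=3$, then Proposition~\ref{prop:monomial} applies. Let $|W|\ge4$. Subnormal
subgroups of $X$ are completely reducible on $W$, so
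$\beta_1(X)\le|W|^{\ga_p}$ by induction. Propositions~\ref{prop:tame}
and~\ref{prop:wreath}(b) now show that $k(GV)\le|W|^{t\ga_p}=|V|^{\ga_p}$.
\end{proof}

\begin{proof}[Proof of Theorem~2]
In (a) let $Q:=O_p(G)$. Then $G/Q$ acts faithfully on $Q/\Phi(Q)$. So
$k(G)\le|\Phi(Q)|\,k(G/\Phi(Q))\le|Q|^{\ga_p}$ by Lemma~\ref{lem:split}(b) and
Theorem~1. In (b), Gasch\"utz's theorem says that $V:=F(G)/\Phi(G)$ is a
faithful completely reducible $G/F(G)$-module of mixed characteristic. By
Lemma~\ref{lem:split}, applied to the Sylow subgroups $V_p$ of $V$, and by
Theorem~1, we get $k(G/\Phi(G))\le\prod_p|V_p|^{\ga_p}$. The claim follows on
multiplying by $|\Phi(G)|$.
\end{proof}

\begin{proof}[Proof of Theorem~3]
Fong's reductions (see \cite[Ch.~X, \S1]{Fe82}) preserve the decomposition
matrix. So we may assume that $B$ is a block of a $p$-solvable group $G$ in
which $Z:=O_{p'}(G)$ is central. All characters of $B$ lie above one linear
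character of $Z$, so $k(B)\le k(G/Z)$ by \cite{Ga70}. With $Q:=O_p(G)$,
Theorem~2(a) gives $k(B)\le|Q|$.

Let $\varphi$ be an irreducible Brauer character in $B$. The projective cover
of the corresponding simple module is free over $Q$, while $Q$ acts trivially
on its head. Hence the Cartan invariants satisfy
$\sum_\psi c_{\varphi\psi}\psi(1)\ge|Q|\,\varphi(1)$ for every $\varphi$. By
the Perron--Frobenius theorem, $\rho(B)\ge|Q|\ge k(B)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al76} {\sc J. L. Alperin}, The main problem of block theory. In:
 \emph{Proceedings of the Conference on Finite Groups}, Academic Press, New
 York, 1976, 341--356.

\bibitem{Atl} {\sc J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and
 R. A. Wilson}, \emph{Atlas of Finite Groups}. Clarendon Press, Oxford, 1985.

\bibitem{Da78} {\sc E. C. Dade}, Endo-permutation modules over $p$-groups, I,
 II. \emph{Ann. of Math. \bf107} (1978), 459--494; {\bf108} (1978), 317--346.

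\bibitem{Fe71} {\sc W. Feit}, The current situation in the theory of finite
 simple groups. In: \emph{Actes du Congr\`es International des
 Math\'ematiciens (Nice, 1970)}, Tome~1, 55--93.

\bibitem{Fe82} {\sc W. Feit}, \emph{The Representation Theory of Finite
 Groups}. North-Holland, Amsterdam, 1982.

\bibitem{FG12} {\sc J. Fulman and R. Guralnick}, Bounds on the number and sizes
 of conjugacy classes in finite Chevalley groups with applications to
 derangements. \emph{Trans. Amer. Math. Soc. \bf364} (2012), 3023--3070.

\bibitem{FG21} {\sc J. Fulman and R. Guralnick}, Enumeration of conjugacy
 classes in affine groups. arXiv:2112.15219.

\bibitem{Ga70} {\sc P. X. Gallagher}, The number of conjugacy classes in a
 finite group. \emph{Math. Z. \bf118} (1970), 175--179.

\bibitem{GM15} {\sc M. Garonzi and A. Mar\'oti}, On the number of conjugacy
 classes of a permutation group. \emph{J. Combin. Theory Ser. A \bf133} (2015),
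 251--260.

\bibitem{Ge20} {\sc M. Geck}, Green functions and Glauberman
 degree-divisibility. \emph{Ann. of Math. \bf192} (2020), 229--249.

\bibitem{GMRS} {\sc D. Gluck, K. Magaard, U. Riese and P. Schmid}, The solution
 of the $k(GV)$-problem. \emph{J. Algebra \bf279} (2004), 694--719.

\bibitem{GM13} {\sc R. M. Guralnick and A. Mar\'oti}, On the non-coprime
 $k(GV)$-problem. \emph{J. Algebra \bf385} (2013), 80--101.

\bibitem{GT05} {\sc R. M. Guralnick and P. H. Tiep}, The non-coprime $k(GV)$
 problem. \emph{J. Algebra \bf293} (2005), 185--242.

\bibitem{HP16} {\sc Z. Halasi and K. Podoski}, Every coprime linear group
 admits a base of size two. \emph{Trans. Amer. Math. Soc. \bf368} (2016),
 5857--5887.

\bibitem{HT94} {\sc B. Hartley and A. Turull}, On characters of coprime
 operator groups and the Glauberman character correspondence. \emph{J. Reine
 Angew. Math. \bf451} (1994), 175--219.

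\bibitem{HMM} {\sc N. N. Hung, A. Mar\'oti and J. Mart\'inez Madrid}, Wreath
 products and the non-coprime $k(GV)$ problem. \emph{Proc. Roy. Soc. Edinburgh
 Sect. A} (2025), doi:10.1017/prm.2025.10083.

\bibitem{Ke06} {\sc T. M. Keller}, Fixed conjugacy classes of normal subgroups
 and the $k(GV)$-problem. \emph{J. Algebra \bf305} (2006), 457--486.

\bibitem{KR93} {\sc L. G. Kov\'acs and G. R. Robinson}, On the number of
 conjugacy classes of a finite group. \emph{J. Algebra \bf160} (1993),
 441--460.

\bibitem{LS74} {\sc V. Landazuri and G. M. Seitz}, On the minimal degrees of
 projective representations of the finite Chevalley groups. \emph{J. Algebra
 \bf32} (1974), 418--443.

\bibitem{LP97} {\sc M. W. Liebeck and L. Pyber}, Upper bounds for the number of
 conjugacy classes of a finite group. \emph{J. Algebra \bf198} (1997),
 538--562.

\bibitem{Ma18} {\sc G. Malle}, On a minimal counterexample to Brauer's
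 $k(B)$-conjecture. \emph{Israel J. Math. \bf228} (2018), 527--556.

\bibitem{Mar05} {\sc A. Mar\'oti}, Bounding the number of conjugacy classes of
 a permutation group. \emph{J. Group Theory \bf8} (2005), 273--289.

\bibitem{Na62} {\sc H. Nagao}, On a conjecture of Brauer for $p$-solvable
 groups. \emph{J. Math. Osaka City Univ. \bf13} (1962), 35--38.

\bibitem{Wa99} {\sc T. Wada}, A lower bound of the Perron--Frobenius eigenvalue
 of the Cartan matrix of a finite group. \emph{Arch. Math. \bf73} (1999),
 407--413.

\bibitem{Ya26} {\sc Q. Yan}, An answer to Thompson's question on nilpotent
 injectors and conjugacy classes. Preprint, 2026, arXiv:2612.03674.

\end{thebibliography}

\end{document}
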